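\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Pic}{Pic}

\title{Inequalities of Noether--Severi type for $3$-folds\\ of general type in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the optimal inequality
$\vol(X)\ge\frac43\chi(\omega_X)-2$
holds for all smooth projective $3$-folds of general type in every characteristic. For irregular $3$-folds it improves to $\vol(X)\ge\frac43\chi(\omega_X)$, and even to $\vol(X)\ge2\chi(\omega_X)$ unless the generic Albanese fiber is a surface of canonical volume $1$. These two bounds are optimal as well. The Albanese fibers may be non-normal, and no minimal model of $X$ is needed.
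\end{abstract}

\section{Introduction}
Unless another field is named, varieties are projective over an algebraically closed field $k$. For a smooth variety $X$ we write $\vol(X)$ for the volume of $K_X$, and $q(X)$ for the dimension of the Albanese variety $\Alb(X)$.

A complex minimal surface of general type satisfies $K^2\ge2\chi-6$ by Noether's theorem. If it is irregular, then $K^2\ge 2\chi$ by a theorem of Bombieri. The search for the counterparts of these bounds for complex $3$-folds went through the following stages.
\begin{itemize}
\item In 1992, Kobayashi \cite{Ko} found infinitely many canonically polarized $3$-folds with $K_X^3=\frac43\chi(\omega_X)-2$.
\item In 2004, M.~Chen \cite[3.9]{Ch} asked for a lower bound of $K_X^3$, linear in $\chi(\omega_X)$, for Gorenstein minimal $3$-folds. In 2006, he and Hacon \cite{CH} obtained one of slope $\frac89$ in the smooth case.
\item Hu \cite{Hu}, building on \cite{CC}, reached the optimal bound $K_X^3\ge\frac43\chi(\omega_X)-2$ for Gorenstein minimal $3$-folds of general type, and $K_X^3\ge\frac43\chi(\omega_X)$ for the irregular ones.
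\item The Gorenstein hypothesis was then removed. Hu and Zhang \cite{HZ} treated irregular $3$-folds. The regular case follows from the inequality $\vol(X)\ge\frac43p_g(X)-\frac{10}3$, due to J.~Chen, M.~Chen and Jiang \cite{CCJ} and completed by M.~Chen, Hu and Jiang \cite{CHJ}.
\end{itemize}

These proofs depend on characteristic zero through vanishing theorems and the positivity of direct images. See \cite[\S5.3.3]{PST} for questions on the geography of $3$-folds in positive characteristic. Our result is the following.

\begin{thm}\label{thm:main}
Let $X$ be a smooth $3$-fold of general type over an algebraically closed field of characteristic $p>0$.
\begin{enumerate}[\upshape(1)]
\item We have $\vol(X)\ge\frac43\chi(\omega_X)-2$.
\item If $q(X)>0$, then $\vol(X)\ge\frac43\chi(\omega_X)$.
\item If $q(X)>0$, then $\vol(X)\ge2\chi(\omega_X)$, unless the Albanese image of $X$ is a curve and the generic fiber of the Albanese fibration has canonical volume $1$.
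\item If the Albanese image is a curve, then $\vol(X)\ge\frac43\chi(\omega_X)+\frac16(q(X)-1)$.
\end{enumerate}
In particular, equality in {\upshape(2)} forces $q(X)=1$ and a generic Albanese fiber of volume $1$.
\end{thm}

\begin{rem}
Together with \cite{CHJ,HZ}, this gives (1) and (2) over every algebraically closed field. The bounds (1), (2) and (3) are optimal for every $p$ (Example~\ref{exa}). We do not determine the best coefficient of $q(X)-1$ in (4); it lies between $\frac16$ and $2$.
\end{rem}

The starting point is the bound $\chi(\omega_X)\le p_g(X)+q(X)-1$. We therefore need estimates for $p_g$ in characteristic $p$, and we prove them along the way. They do not suffice for the theorem. If $X$ is fibered over a curve $B$ of genus at least $2$, the term $q(X)-1$ grows as fast as the volume along \'etale covers. Over $\mathbb{C}$ one controls it by the nefness of $K_{X/B}$ on a minimal model. In characteristic $p$ this nefness fails already for surfaces \cite{Ra}, and the geometric generic fiber can be a non-normal rational surface. The heart of the paper is Proposition~\ref{prop:wild}, which bounds $\vol(X)$ below in terms of $g(B)$ for an arbitrary fibration. It combines Ejiri's weak positivity theorem \cite{Ej}, applied after an inseparable base change, with an adjunction estimate on horizontal divisors (Proposition~\ref{prop:key}).

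Several tools are adapted from earlier work. Proposition~\ref{prop:ext} is the extension argument of Siu and P\u{a}un \cite{Siu,Pau}, with $L^2$ methods replaced by the trace of Frobenius as in Schwede \cite{Sch}. The use of extension theorems in this problem, and the computation in Lemma~\ref{lem:surface}, follow \cite{CCJ}. The passage to the limit along \'etale covers follows Pardini \cite{Par}, Barja \cite{Ba} and Hu \cite{Hu}.

\section{Notation and the set-up}
From now on $\operatorname{char}k=p>0$. We may assume that $k$ is uncountable. The letters $Q,Q'$ denote powers of $p$. A \emph{fibration} is a morphism $f\colon V\to B$ onto a smooth curve with $f_*\OO_V=\OO_B$. If $V$ is smooth, its generic fiber is regular and geometrically integral \cite[Corollary 7.3]{Bad}.

We use the following facts without further comment.
\begin{itemize}
\item A $3$-fold has a projective resolution which is an isomorphism over the regular locus. On a smooth $3$-fold, ideals can be principalized and surfaces have embedded resolutions \cite{CP,Cu}.
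\item A regular projective surface with big canonical divisor, over any field, has a regular model with nef canonical divisor. This model is obtained by contracting curves $\Gamma$ with $K\cdot\Gamma=\Gamma^2=-h^0(\OO_\Gamma)$ \cite{Tan}.
\item The volume is continuous, and is multiplied by the degree under generically finite pull-back. Siu's inequality $\vol(A-A')\ge A^3-3A^2\cdot A'$ holds for nef classes on a $3$-fold. Fujita's approximation theorem holds \cite{Tak}.
\end{itemize}

Let $L$ be a big $\QQ$-divisor on a smooth $3$-fold $V$, with stable base locus $\BB(L)$. For a prime divisor $S$, the condition $S\not\subset\BB_+(L)$ means that $L$ is $\QQ$-linearly equivalent to an ample divisor plus an effective divisor not containing $S$. For divisible $m$, let $mA_m$ be the movable part of $|mL|$ on a birational model where it is free. We often omit pull-backs to such models from the notation. Limits in $m$ are taken along divisibility, and Fujita's theorem says that $A_m^3\to\vol(L)$. For $S\not\subset\BB(L)$, with strict transform $S_m$, put
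\[
\|L^2\cdot S\|=\sup_m A_m^2\cdot S_m=\lim_m A_m^2\cdot S_m .
\]

\begin{lem}\label{lem:orth}
Suppose that $L\equiv N+\sum z_iZ_i+E$, where $N$ is nef, $E$ is effective, $z_i\ge0$, and the prime divisors $Z_i$ are not in $\BB(L)$. Then
\[
\vol(L)\ge\lim_m A_m^2\cdot N+\sum z_i\|L^2\cdot Z_i\|.
\]
\end{lem}
\begin{proof}
It suffices to show that $A_m^2\cdot L\to\vol(L)$. This is the orthogonality estimate of \cite{BDPP}, whose proof we recall. Take $H$ with $H\pm L$ ample, and let $0<t\le1$. Siu's inequality for $A_m+t(L+H)$ and $t(A_m+H)$ gives
\[
\vol(L)\ge\vol(A_m+t(L-A_m))\ge A_m^3+3tA_m^2\cdot(L-A_m)-Ct^2,
\]
where $C$ depends only on $H^3$. Let $m\to\infty$ and then $t\to0$.
\end{proof}

We now turn to the extension of sections. Let $V$ be smooth and projective over a finitely generated extension $k'$ of $k$, and let $S\subset V$ be a regular prime divisor. The trace of the absolute Frobenius, $\mathrm{Fr}_*(\omega_V(S))\to\omega_V(S)$, restricts to the trace $\mathrm{Fr}_*\omega_S\to\omega_S$. The latter is surjective; let $\mathcal B$ be its kernel. We call a very ample divisor $A$ on $S$ \emph{large} if $H^1(S,\mathcal B\otimes\OO_S(QA))=0$ for all $Q=p^e\ge1$. For such $A$ and any effective divisor $C$ on $S$, the trace
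\begin{equation}\label{eq:trace}
H^0(S,K_S+QA-C)\to H^0(S,K_S+A)\quad\text{is surjective for }Q\gg0 .
\end{equation}
Indeed, $\mathrm{Fr}^{e}_*(\omega_S(-C))\to\omega_S$ is surjective for some $e$, because $S$ is regular. By Serre vanishing, $H^0(K_S+p^eQA-C)$ maps onto $H^0(K_S+QA)$ for $Q\gg0$. This space maps onto $H^0(K_S+A)$ because $A$ is large.

\begin{lem}\label{lem:step}
Let $G$ be a divisor on $V$ with $S\not\subset\BB_+(G)$. Suppose that $G|_S\sim D+A$, where $D$ is effective with defining section $b$ and $A$ is large. Suppose that $bW$ extends to $H^0(V,G)$ for some base point free subspace $W\subset H^0(S,A)$. Then $bH^0(S,K_S+A)$ extends to $H^0(V,K_V+S+G)$.
\end{lem}
\begin{proof}
Choose $H$ on $V$ so ample that all sections of $K_S+H|_S$ extend to $K_V+S+H$, and that $K_S+H|_S$ is $0$-regular with respect to $A$. Then
\[
W^n\cdot H^0(K_S+H|_S)=H^0(K_S+H|_S+nA)\quad\text{for all }n\ge0 .
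\]
Write $cG\sim H+C$, with $c\geq 1$ and $C$ effective and not containing $S$. Multiply the extensions of $(bW)^{Q-c}$ and of $H^0(K_S+H|_S)$ by the equation of $C$. This shows that every section of $K_S+QG|_S$ vanishing along $C|_S+(Q-c)D$ extends to $K_V+S+QG$. In particular $b^QH^0(K_S+QA-C|_S)$ extends. Now apply the trace on $V$ and use \eqref{eq:trace}.
\end{proof}

\begin{prop}\label{prop:ext}
Let $\dim V=3$ and $L\sim_\QQ K_V+S+N+E$. Assume that the $\QQ$-divisor $N$ is semiample, that the $\QQ$-divisor $E$ is effective and does not contain $S$, and that $S\not\subset\BB_+(L)$.
\begin{enumerate}[\upshape(a)]
\item We have $\|L^2\cdot S\|\ge\vol(K_S+N|_S)$.
\item If $E=0$ and $K_S+N|_S$ is ample, then $\BB(L+H)\cap S=\emptyset$ for every ample $\QQ$-divisor $H$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $r$ be sufficiently divisible, so that in particular $|rN|$ is free, and let $u$ be the equation of $rE$. By the vanishing theorems of Serre and Fujita, there is a very ample $A$ on $V$ with two properties. First, $H^0(V,A)\to H^0(S,A)$ is onto. Second, the divisors
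\[
G_i=A+rN+i(K_V+S),\qquad 0\le i\le r,
\]
are ample and have large restrictions to $S$. We claim that for all $j\ge0$ and all nonzero $s_1,\dots,s_j\in H^0(S,r(K_S+N|_S))$,
\begin{equation}\label{eq:ext}
u^js_1\cdots s_j\,H^0(S,A)\quad\text{extends to}\quad H^0(V,jrL+A).
\end{equation}
This holds for $j=0$. Assume it for $j$, and put $b=u^js_1\cdots s_j$. Multiplying by $H^0(V,rN)$, we find a free subspace $W\subset H^0(S,G_0)$ such that $bW$ extends to $jrL+G_0$. After $r$ applications of Lemma~\ref{lem:step}, the space $bH^0(S,G_r)$ extends to $jrL+G_r$. It contains $bs_{j+1}H^0(S,A)$. Multiplication by $u$ gives \eqref{eq:ext} for $j+1$.

Choose $c$ such that $|cL-A|$ has a member not containing $S$. By \eqref{eq:ext}, the movable part of the restriction of $|(jr+c)L|$ to $S$ dominates $jM_r$, where $M_r$ is the resolved movable part of $|r(K_S+N|_S)|$. Hence $(jr+c)^2\|L^2\cdot S\|\ge j^2M_r^2$. Letting $j\to\infty$ and then $r\to\infty$ proves (a).

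In (b) we may take $|r(K_S+N|_S)|$ free. Then $|jrL+A|$ has no base point on $S$, and $|jrH-A|$ is free for large and divisible $j$.
\end{proof}

In place of Bertini's smoothness theorem we use generic members. Let $|M|$ be a free system of positive dimension on a smooth $3$-fold $X$, let $k'$ be the function field of $|M|$, and let $S\subset V=X_{k'}$ be the generic member. It is a localization of a projective bundle over $X$. So it is regular, integral and flat over $X$, and it lies in no proper closed subset defined over $k$. For every big $L$ on $X$ we thus have $S\not\subset\BB_+(L)$ and $\|L^2\cdot S\|=\lim A_m^2\cdot M$. In the same way, the generic fiber of a fibration $X\to B$ is a regular prime divisor on $X_{k(B)}$. It is not contained in $\BB_+(L)$, and it is numerically equivalent to a closed fiber.

Let $W$ be a smooth variety over an algebraically closed field. An effective $\QQ$-divisor $\Gamma$ on $W$ is \emph{$F$-regular} if at each closed point $x$ the local equation of $\lceil Q\Gamma\rceil$ lies outside the Frobenius power $\mm_x^{[Q]}$ for some $Q$. This condition is open in $x$ and persists when $Q$ increases, so one $Q$ works for all $x$. For that $Q$ we have (cf.~\cite{Sa}):
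\begin{equation}\label{eq:small}
\Gamma+\Xi\ \text{ is $F$-regular whenever $\Xi\ge0$ has multiplicity $<1/Q$ at every point.}
\end{equation}
To see this, let $\varphi$ and $\xi$ be equations of $\lceil Q\Gamma\rceil$ and $\lceil QQ'\Xi\rceil$ at $x$. For $Q'\gg0$ we have $\xi\notin\mm_x^{[Q']}$. Flatness of Frobenius gives $(\mm_x^{[QQ']}:\varphi^{Q'})=(\mm_x^{[Q]}:\varphi)^{[Q']}\subset\mm_x^{[Q']}$. Hence $\varphi^{Q'}\xi\notin\mm_x^{[QQ']}$.

\begin{lem}[cf.~\cite{Ej}]\label{lem:ejiri}
Let $f\colon V\to B$ be a fibration such that $V$ and the geometric generic fiber $V_{\bar\eta}$ are smooth. Let $\rho\colon V_{\bar\eta}\to W$ be a birational morphism onto a smooth variety. Let $\Gamma\ge0$ be a $\QQ$-divisor on $V$ with $\Gamma|_{V_{\bar\eta}}=\rho^*\Gamma_W$, where $\Gamma_W$ is $F$-regular and $K_W+\Gamma_W$ is ample. Then $K_{V/B}+\Gamma$ is pseudo-effective.
\end{lem}
\begin{proof}
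Replacing $\Gamma$ by $\frac{Q}{Q+1}\Gamma$ with $Q\gg0$, we may assume that $a\Gamma$ is integral for some $a$ prime to $p$. Put $R_m=H^0(V_{\bar\eta},am(K_{V_{\bar\eta}}+\Gamma))$. By \cite[Theorem 1.1]{Ej}, the bundle $f_*\OO_V(am(K_{V/B}+\Gamma))$ is nef for $m\gg0$ under two conditions: the ring $\bigoplus R_m$ is finitely generated, and for $m\gg0$ the space $R_m$ equals the stable image $S^0$ of the Frobenius traces of the pair $(V_{\bar\eta},\Gamma)$.

The sources and targets of these traces are spaces of sections of positive multiples of $K_{V_{\bar\eta}}+\rho^*\Gamma_W$. So they coincide with those of $(W,\Gamma_W)$. This last pair is $F$-pure by Fedder's criterion, and $K_W+\Gamma_W$ is ample. Both conditions therefore hold, as is shown in \cite[\S3]{Ej}. A divisor with a nonzero nef direct image is pseudo-effective.
\end{proof}

To reach a smooth generic fiber we change the base. Let $V\to B$ be a fibration, with $V$ smooth of dimension $2$ or $3$. A resolution of its geometric generic fiber is defined over the function field of some finite cover $B'\to B$. It is then the geometric generic fiber of a resolution $V'$ of $V\times_BB'$. Let $\pi\colon V'\to V$ be the induced morphism. The variety $V\times_BB'$ is an integral divisor in $V\times B'$, and its dualizing sheaf relative to $B'$ is the pull-back of $\omega_{V/B}$. Since normalization subtracts the conductor,
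\begin{equation}\label{eq:bc}
K_{V'/B'}\sim\pi^*K_{V/B}-\Delta+E,
\end{equation}
where $\Delta$ and $E$ are effective and $E$ is exceptional over the normalization of $V\times_BB'$.

\begin{lem}\label{lem:ruled}
Let $S\to B$ be a fibration of a smooth surface, with fiber $G$. If $A$ is a nef $\QQ$-divisor and $A\cdot G=e>2$, then $\vol(K_{S/B}+A)\ge(1-\frac2e)A^2$.
\end{lem}
\begin{proof}
By \eqref{eq:bc} we may assume that the generic fiber is smooth. If it has positive genus, Lemma~\ref{lem:ejiri} for small ample $\Gamma$ shows that $K_{S/B}$ is pseudo-effective. The volume is then at least $A^2$.

Suppose the genus is $0$. As $K_S\cdot G=-2$, the $(-1)$-curves of a singular fiber have total multiplicity at least $2$. So one of them has $A$-degree at most $e/2$. Contracting such curves one at a time, we obtain $\rho\colon S\to S_0$ onto a $\PP^1$-bundle, with $A=\rho^*A_0-\sum m_iE_i$. Here the $E_i$ are the total transforms of the exceptional curves and $0\le m_i\le e/2$. The divisor
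\[
D=\rho^*(K_{S_0/B}+A_0)-\sum_{m_i>1}(m_i-1)E_i
\]
satisfies $D\le K_{S/B}+A$ and $D\cdot G>0$. Hence $\vol(K_{S/B}+A)\ge D^2$ by Riemann--Roch. Finally, $(K_{S_0/B}+A_0)^2=(1-\frac2e)A_0^2$, and $(m_i-1)^2\le(1-\frac2e)m_i^2$ when $1<m_i\le e/2$.
\end{proof}

\begin{lem}\label{lem:clifford}
Let $W$ be an integral Gorenstein variety of dimension $n$, and let $M$ be a Cartier divisor with $h^0(K_W-M)>0$. If an $r$-dimensional free subspace of $H^0(M)$ defines a generically finite morphism, then $M^n\ge2(r-n)$.
\end{lem}
\begin{proof}
The image has degree at least $r-n$, so we may assume that the morphism is birational. Then $n-1$ general members cut out an integral Gorenstein curve. On it, $M$ is special and has at least $r-n+1$ sections. Apply Clifford's theorem.
\end{proof}

We end this section with the set-up for fibered $3$-folds. Let $f\colon X\to B$ be a fibration of a smooth $3$-fold of general type, with closed fiber $F$. Put
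\[
g=g(B),\qquad \kappa=2g-2,\qquad L=K_X+F,
\]
and let $v$ be the canonical volume of the generic fiber $X_\eta$ over $k(B)$. We call $f$ \emph{prepared} if $K_{X_\eta}$ is nef. This can be arranged birationally, by spreading out the minimal model of $X_\eta$ and resolving. In particular $v$ is a positive integer. It does not change under \'etale covers of $B$.

Let $f$ be prepared and let $H$ be an ample $\QQ$-divisor. Apply Proposition~\ref{prop:ext}(b) on $X_{k(B)}$, with $S=X_\eta$ and $N=F-S+\frac12H$. We find that
\begin{equation}\label{eq:vertical}
\BB(L+H)\ \text{ does not meet }X_\eta .
\end{equation}
So the divisors $A_m$ attached to $L+H$ satisfy $A_m^2\cdot F=(K_X+H)^2\cdot F$. Siu's inequality for $A_m-F$ gives, as $m\to\infty$ and $H\to0$,
\begin{equation}\label{eq:KL}
\vol(X)\ge\vol(L)-3v .
\end{equation}

\begin{prop}\label{prop:key}
Let $f$ be prepared and let $L\sim_\QQ f^*D+Z$, where $\deg D=x>0$ and $Z=\sum z_iZ_i$ with $z_i>0$. Put $d_i=K_X\cdot F\cdot Z_i$, so that $d_i\in\mathbb Z_{\ge0}$ and $\sum z_id_i=v$. Then $\vol(L)\ge xv$. Suppose moreover that either $g\ge1$, or $v=1$, $x\ge1$ and $Z$ is integral. Then
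\begin{equation}\label{eq:key}
\vol(L)\ge xv+\sum_{d_i>0}z_i\,\frac{d_i(x+z_i)+z_i\kappa}{1+2z_i}.
\end{equation}
\end{prop}
\begin{proof}
Fix an ample $\QQ$-divisor $H$ and let $A_m$ refer to $L+H$. If $d_i>0$, then $Z_i$ is horizontal, so $Z_i\not\subset\BB_+(L+H)$ by \eqref{eq:vertical}. Put $w_i=\|(L+H)^2\cdot Z_i\|$. Lemma~\ref{lem:orth} gives
\[
\vol(L+H)\ge xv+\sum_{d_i>0}z_iw_i .
\]
Since we may let $H\to0$, it remains to bound each $w_i$ below by the fraction in \eqref{eq:key}. We drop the index $i$.

Let $Y\to X$ be a smooth birational model on which $A_m$ is defined and the strict transform $S$ of $Z_i$ is smooth. Put $L_Y=K_Y+F+H$. It is the pull-back of $L+H$ plus an effective exceptional divisor. So $\|L_Y^2\cdot S\|=w$ and $S\not\subset\BB_+(L_Y)$. Both $L_Y-A_m$ and $L_Y-f^*D-zS$ are $\QQ$-linearly equivalent to effective divisors not containing $S$. For rational $t>2$ we can therefore write
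\[
\Bigl(t+1+\frac1z\Bigr)L_Y\sim_\QQ K_Y+S+N+E,\qquad N=tA_m+F+\frac1zf^*D,
\]
with $E$ effective and not containing $S$. The divisor $N$ is semiample.

Let $S\to B_1\to B$ be the Stein factorization. Let $n$ be the degree of $B_1\to B$, and let $G$ be a fiber of $S\to B_1$. The number $e=K_X\cdot G=d/n$ is a positive integer, and $A_m\cdot G\ge e$ by \eqref{eq:vertical}. We have
\[
K_S+N|_S\equiv K_{S/B_1}+tA_m|_S+cG,\qquad c=n\Bigl(1+\frac xz\Bigr)+2g(B_1)-2 .
\]
Under the second hypothesis $z=d=n=e=1$. So under either hypothesis $c\ge0$ and $ce\ge d(1+\frac xz)+\kappa$. Proposition~\ref{prop:ext}(a) and Lemma~\ref{lem:ruled} give
\[
\Bigl(t+1+\frac1z\Bigr)^2w\ge\Bigl(1-\frac2t\Bigr)\bigl(t^2A_m^2\cdot S+2tce\bigr).
\]
As $m\to\infty$, the right side tends to $(t-2)(tw+2ce)$. The terms in $t^2$ now cancel. Dividing by $2t$ and letting $t\to\infty$, we get $(2+\frac1z)w\ge ce$. This is the required bound.
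\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
In this section $X$ is a smooth $3$-fold of general type. For a fibration of $X$ we keep the notation $g,\kappa,v,L$ of Section~2.

\begin{lem}\label{lem:compare}
We have $\chi(\omega_X)\le p_g(X)+q(X)-1$.
\end{lem}
\begin{proof}
The Picard scheme has tangent space $H^1(\OO_X)$ and obstruction space $H^2(\OO_X)$. So its dimension $q(X)$ is at least $h^1(\OO_X)-h^2(\OO_X)$.
\end{proof}

The next two lemmas are used in both the regular and the irregular case.

\begin{lem}\label{lem:pencil}
Let $f\colon X\to B$ be a fibration, and let $D$ be a divisor of degree $a\ge1$ on $B$ with $h^0(K_X-f^*D)>0$. If $v=1$, then $\vol(X)\ge\frac43a+\frac23g-2$. If $v\ge2$, then $\vol(X)\ge2a^3/(a+1)^2\ge2a-4$.
\end{lem}
\begin{proof}
We may assume that $f$ is prepared. Apply Proposition~\ref{prop:key} with $x=a+1$ and $Z\in|K_X-f^*D|$. If $v=1$, the sum in \eqref{eq:key} has a single term, with $z_i=d_i=1$. So $\vol(L)\ge a+1+\frac13(a+2g)$, and we conclude by \eqref{eq:KL}. If $v\ge2$, then $\vol(L)\ge2(a+1)$. Since $\frac{a+1}aK_X-L\equiv\frac1aZ$, we have $\vol(X)\ge(\frac a{a+1})^3\vol(L)$.
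\end{proof}

\begin{lem}\label{lem:surface}
Let $\psi\colon X\to\Sigma$ be a morphism onto a surface, and let $H$ be a free Cartier divisor on $\Sigma$ with $d=H^2>0$ and $h^0(K_X-\psi^*H)>0$. Let $g=0$, or let $g$ be the genus of a smooth curve onto which $\Sigma$ maps. Then
\[
\vol(X)\ge\min\Bigl\{\frac{3d-1}2,\ \frac{4d+2g-2}3\Bigr\}\ge\frac{4d-2}3 .
\]
\end{lem}
\begin{proof}
Passing to the Stein factorization can only increase $d$. So assume that $\Sigma$ is normal and $\psi_*\OO_X=\OO_\Sigma$. Let $C$ be the generic member of the complete system $|H|$, defined over $k'$. Then $S=\psi^{-1}(C)$ is the generic member of $|\psi^*H|$. Both are regular. Since $2K_X\sim K_X+S+(K_X-\psi^*H)$, Lemma~\ref{lem:orth} and Proposition~\ref{prop:ext}(a) give
\[
4\vol(X)\ge\|(2K_X)^2\cdot S\|\ge\vol(K_S).
\]

The curve $C$ is geometrically irreducible by Bertini's theorem. To see that it is geometrically reduced, take $H$ effective and view $H^0(H)$ as a space of rational functions. If one of these functions is a $p$-th power, then its $p$-th root also lies in $H^0(H)$. So some element of $H^0(H)$ has nonzero differential, and $C$ is generically smooth. Hence $C$ is geometrically integral, and $p_a(C)\ge g$. It also follows that an integral curve $\Gamma$ which is finite of degree $\gamma$ over $C$ satisfies $h^0(\OO_\Gamma)\le\gamma$.

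Put $\Phi=\psi^*H|_S$. It is the pull-back of a divisor of degree $d$ on $C$, and $K_S-2\Phi$ is effective. Let $S\to S_0$ be the contraction to the minimal model. Suppose that it contracts a curve dominating $C$. The first such contraction raises $\Phi^2$ to $(d\gamma)^2/h^0(\OO_\Gamma)\ge d^2$. So $K_{S_0}^2\ge4d^2\ge6d-2$.

Otherwise $S_0$ maps to $C$, and $K_{S_0}\sim2\Phi+Z$ with $Z\ge0$. The degree $e$ of $K_{S_0}$ on the generic fiber is positive and even, and $K_{S_0}^2=2de+K_{S_0}\cdot Z$. We may thus assume $e=2$. Let $\Gamma$ be a horizontal component of $Z$, of multiplicity $z$ and degree $\gamma$. Then $K_{S_0}\cdot\Gamma\ge2d\gamma+z\Gamma^2$, and adjunction gives
\[
(1+z)K_{S_0}\cdot\Gamma\ge2d\gamma-2z\chi(\OO_\Gamma).
\]
The numbers $z\gamma$ add up to $2$. If all $z$ equal $1$, then $K_{S_0}\cdot\Gamma\ge(d-1)\gamma$, so $K_{S_0}^2\ge6d-2$. If $z=2$, then $\Gamma\cong C$, so $K_{S_0}^2\ge4d+\frac43(d+2g-2)$.
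\end{proof}

\begin{prop}\label{prop:regular}
If $q(X)=0$, then $\vol(X)\ge\frac43\chi(\omega_X)-2$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:compare} it suffices to prove $\vol(X)\ge\frac43p_g-\frac{10}3$. We may assume that $p_g\ge3$ and that the movable part of $|K_X|$ is free. If the canonical image is a curve, use Lemma~\ref{lem:pencil} with $a\ge p_g-1$, noting that $2a^3/(a+1)^2\ge\frac43a-2$. If it is a surface, use Lemma~\ref{lem:surface} with $d\ge p_g-2$. If it is a $3$-fold, then $p_g\ge4$, and $\vol(X)\ge2p_g-6$ by Lemma~\ref{lem:clifford}.
\end{proof}

Now let $q=q(X)>0$, and let $\alpha\colon X\to\Alb(X)$ be the Albanese morphism. For $m$ prime to $p$, let $\tau_m\colon X_m\to X$ be the pull-back of multiplication by $m$, and let $\alpha_m\colon X_m\to\Alb(X)$ be the induced morphism. The cover $\tau_m$ is connected and \'etale of degree $m^{2q}$. It multiplies $\vol$ and $\chi$ by this degree. Put
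\[
h=\min\{h^0(\omega_X\otimes\alpha^*P) : P\in\Pic^0(\Alb(X))\}.
\]
A proper closed subset of a $q$-dimensional abelian variety contains $O(m^{2q-2})$ points of order dividing $m$. Hence
\begin{equation}\label{eq:pgm}
p_g(X_m)=\sum_{P^{m}=\OO}h^0(\omega_X\otimes\alpha^*P)=m^{2q}h+O(m^{2q-2}).
\end{equation}

\begin{prop}\label{prop:alb2}
If $\dim\alpha(X)\ge2$, then $\vol(X)\ge2\chi(\omega_X)$.
\end{prop}
\begin{proof}
Fix a very ample $H$ on $\Alb(X)$. Fix also a smooth very ample surface $R\subset X$ such that $\dim\alpha(R)=2$ and $R-K_X$ is ample. Let $R_m=\tau_m^*R$, and let $G_m$ be a general member of $\alpha_m^*|H|$. Then $m^2G_m\equiv\tau_m^*\alpha^*H$. By Bertini's theorem, $G_m$ and $G_m\cap R_m$ are irreducible, though possibly not reduced.

Let $C=(G_m\cap R_m)_{\rm red}$. A morphism from $X_m$ to an abelian variety which contracts $C$ also contracts $R_m$, by the Hodge index theorem. It is then constant, because $R_m$ is ample. So $C$ generates $\Alb(X_m)$, and adjunction on $R_m$ gives $q(X_m)\le p_a(C)=O(m^{2q-2})$. Lemma~\ref{lem:compare} for $X_m$ and \eqref{eq:pgm} now yield $\chi(\omega_X)\le h$. We may assume $h>0$.

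Write $G_m=eD$ with $D$ prime. For $j\ge0$, restrict $H^0(K_{X_m}-jD)$ to $D$. Since $R_m-K_{X_m}+jD$ is nef, the resolved movable part $M$ of the restricted system satisfies $M^2\le M\cdot R_m\le R_m^2\cdot D$. So the restriction has dimension at most
\[
\max\{M^2+2,\ M\cdot R_m+1\}\le3R_m^2\cdot D.
\]
Summing over $0\le j<e$, we get
\[
h^0(K_{X_m}-G_m)\ge p_g(X_m)-3R_m^2\cdot G_m=m^{2q}h+O(m^{2q-2}).
\]
Thus for $m\gg0$ the morphism $\alpha_m$ factors rationally through the canonical map of $X_m$. In particular the canonical image has dimension at least $2$.

If it has dimension $3$, then $\vol(X_m)\ge2p_g(X_m)-6$ by Lemma~\ref{lem:clifford}. If it is a surface, it is not ruled, so the canonical divisor of its resolution is pseudo-effective. Clifford's theorem and Riemann--Roch on a general hyperplane section then show that its degree is at least $2p_g(X_m)-4$. Lemma~\ref{lem:surface} gives $\vol(X_m)\ge2p_g(X_m)-6$ again. Dividing by $m^{2q}$ and letting $m\to\infty$, we obtain $\vol(X)\ge2h$.
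\end{proof}

We come to fibrations over curves of positive genus. The next proposition will handle the case $h>0$.

\begin{prop}\label{prop:sheaf}
Let $f\colon X\to B$ be a fibration, and let $\EE\subset f_*\omega_X$ be globally generated of degree $\delta>0$. If $v\ge2$, then $\vol(X)\ge2\delta-3v$. In all cases,
\[
\vol(X)\ge\min\Bigl\{\frac32\delta,\ \frac43\delta+\frac23(g-1)\Bigr\}-3v .
\]
\end{prop}
\begin{proof}
Assume that $f$ is prepared, and let $r$ be the rank of $\EE$. On a smooth birational model $Y\to X$, the sheaf $\EE$ defines a morphism $\phi\colon Y\to\PP(\EE)$. Let $\Sigma$ be its image and $n=\dim\Sigma$. Let $T$ be the tautological divisor and $M=\phi^*T$. Then $T$ is free and $h^0(K_Y-M)>0$. A general fiber of $\Sigma\to B$ is integral and non-degenerate in $\PP^{r-1}$, so it has degree $\nu\ge r-n+1$.

If $n=1$, then $r=1$ and Lemma~\ref{lem:pencil} applies. For $n\ge2$ we claim that
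\begin{equation}\label{eq:degree}
T^n\cdot\Sigma\ge\frac{\nu}{r-n+1}\,\delta .
\end{equation}
Take $n-1$ general sections of $\EE$. The quotient $\EE'$ by these sections is a bundle of rank $r-n+1$ and degree $\delta$. The curve $\Sigma\cap\PP(\EE')$ meets a general fiber of $\PP(\EE')$ in $\nu$ reduced points, which span that fiber. After a Galois base change, of degree $N$ say, the horizontal part of this curve splits into $\nu$ sections. Their $T$-degrees add up to at most $N\,T^n\cdot\Sigma$. Some $r-n+1$ of them are generically independent. The pull-back of $\EE'$ embeds in the direct sum of the corresponding quotient line bundles, so their $T$-degrees add up to at least $N\delta$. In particular $T^n\cdot\Sigma>0$, and the curve is irreducible by Bertini's theorem. The $\nu$ sections are then conjugate and have the same $T$-degree. This proves \eqref{eq:degree}.

\textbf{Case 1.} $n=3$.

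By \eqref{eq:degree}, and Lemma~\ref{lem:clifford} on a general fiber of $Y\to B$,
\[
\vol(X)\ge M^3\ge\frac{M^2\cdot F}{r-2}\,\delta\ge2\delta .
\]

\textbf{Case 2.} $n=2$.

Here $T^2\cdot\Sigma\ge\delta$, so the second assertion follows from Lemma~\ref{lem:surface}. Suppose that $v\ge2$. Write $M^2\equiv dC$, where $C$ is a general fiber of the Stein factorization of $\phi$ and $d\ge\delta$. Over the separable closure of $k(B)$, such a fiber gives a nonzero nef divisor $C$ on the regular surface $X_\eta$. The number $K_{X_\eta}\cdot C+C^2$ is even. So $K_{X_\eta}\cdot C=1$ would give $C^2\ge1$, and then $v=1$ by the Hodge index theorem. Hence $K_X\cdot C\ge2$.

Let $H$ be ample and let $A_m$ refer to $L+H$. For divisible $m$ we have $A_m\ge M$. By \eqref{eq:vertical}, $\vol(L+H)\ge A_m\cdot M^2\ge2d$. Let $H\to0$ and use \eqref{eq:KL}.
\end{proof}

When $h=0$ there may be no canonical sections at all. The genus of the base must then bound the volume by itself.

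\begin{prop}\label{prop:wild}
For every fibration $f\colon X\to B$ we have $\vol(X)\ge\frac32(g-1)$. If $v\ge2$, then $\vol(X)\ge2(g-1)$.
\end{prop}
\begin{proof}
Assume that $g\ge2$ and that $f$ is prepared. We shall prove that $\vol(L)\ge\frac34\kappa$, and that $\vol(L)\ge\kappa$ if $v\ge2$. This suffices, because the error $3v$ in \eqref{eq:KL} disappears in the limit along \'etale covers of $B$.

Let $\mu=\sup\{x : L-xF\text{ is big}\}$. In Proposition~\ref{prop:key} we have $1/d_i\ge z_i/v$. So \eqref{eq:key} and continuity give
\begin{equation}\label{eq:mu}
\vol(L)\ge v\Bigl(x+\inf_{z\ge0}\frac{x+z^2\kappa/v}{1+2z}\Bigr)\qquad\text{for }0<x\le\mu .
\end{equation}
Our task is to bound $\mu$ from below.

Take a resolution $\widetilde W$ of the geometric generic fiber. Successively contract the $(-1)$-curves on which the pull-back of $K_X$ has degree $0$. We obtain a morphism $\rho\colon\widetilde W\to W$ onto a smooth surface, and $K_X$ pulls back to $\rho^*\Lambda$. The Cartier divisor $\Lambda$ is nef, has $\Lambda^2=v$, and is positive on every $(-1)$-curve. By the classification of extremal rays on smooth surfaces, one of the following holds.
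\begin{enumerate}[(i)]
\item $K_W+\Lambda$ is nef.
\item $K_W+2\Lambda$ is nef, and either $W$ is a $\PP^1$-bundle whose rulings have $\Lambda$-degree $1$, or $(W,\Lambda)=(\PP^2,\OO(2))$.
\item $(W,\Lambda)=(\PP^2,\OO(1))$.
\end{enumerate}
Let $\pi\colon X'\to X$ be as in \eqref{eq:bc}, with geometric generic fiber $\widetilde W$, and let $N$ be its degree. We choose $B'$ so that $\rho$, an ample effective divisor on $W$, and the identification in (iii) are all defined over $k(B')$. For a divisor $\Theta$ on $X'$ put $\Theta_W=\rho_*(\Theta|_{\widetilde W})$. If $\Theta|_{\widetilde W}$ is numerically a multiple of $\rho^*\Lambda$, then $\Theta|_{\widetilde W}=\rho^*\Theta_W$.

\textbf{Step 1.} \emph{There are effective $\QQ$-divisors $\Xi\sim_\QQ\pi^*L$ such that $\Xi_W$ has arbitrarily small multiplicity at all points.}

Write $L\sim_\QQ H+E$ with $H$ ample and $E\ge0$. Then $(1+\varepsilon)L\sim_\QQ(L+\varepsilon H)+\varepsilon E$. By \eqref{eq:vertical}, some system $|m(L+\varepsilon H)|$ has no base point on $\widetilde W$. Choose $n$ of its members such that no point of $\widetilde W$ lies on more than two of them. Their multiplicities on $\widetilde W$ are bounded independently of $n$, so their average has multiplicities $O(1/n)$. Taking $\varepsilon$ small and then $n$ large gives $\Xi$ with small multiplicities on $\widetilde W$. These bound the multiplicities of $\Xi_W$, because $\Xi|_{\widetilde W}=\rho^*\Xi_W$.

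\textbf{Step 2.} \emph{Let $s$ be a positive integer such that $K_W+s\Lambda$ is nef. Let $\Theta\equiv\pi^*(tL-\theta F)$ be an effective $\QQ$-divisor, with $0\le t\le s$, such that $\Theta_W$ is $F$-regular. Then}
\begin{equation}\label{eq:theta}
(1+s)\mu\ge\kappa+\theta .
\end{equation}

Let $H'\ge0$ be a divisor on $X'$ whose restriction to $\widetilde W$ is the pull-back of an ample divisor on $W$. By Step~1 and \eqref{eq:small}, Lemma~\ref{lem:ejiri} applies to $\Gamma=\Theta+(s-t)\Xi+\varepsilon H'$ for a suitable $\Xi$ and all small $\varepsilon>0$. Hence $K_{X'/B'}+\pi^*(sL-\theta F)$ is pseudo-effective. Push this forward to $X$ and use \eqref{eq:bc}. It follows that
\[
K_{X/B}+sL-\theta F\equiv(1+s)L-(\kappa+1+\theta)F
\]
is pseudo-effective, which gives \eqref{eq:theta}.

Taking $\Theta=0$, we get $\mu\ge\kappa/2$ in case (i) and $\mu\ge\kappa/3$ in case (ii).

\textbf{Step 3.} \emph{In case {\upshape(ii)} with $v=1$, we have $\mu\ge\kappa/2$.}

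Here $W$ is a $\PP^1$-bundle. Take rational numbers $0<x<\mu$ and $0<t<1$, and an effective $Z\sim_\QQ L-xF$. Put $\Theta=t\pi^*Z$. Let $\ell$ be the ruling through a given point of $W$. Write $\Theta_W=b\ell+\Theta'$, with $\ell$ not in the support of $\Theta'$. Then $b\le\Lambda\cdot\Theta_W=t$ and $\Theta'\cdot\ell=t$.

Choose local coordinates $u_1,u_2$ at the point, with $\ell=\{u_1=0\}$. For $Q\gg0$, the equation of $\lceil Q\Theta_W\rceil$ is $u_1^i\varphi$, where $i<Q$ and $\varphi(0,u_2)$ vanishes to order less than $Q$. It therefore lies outside $(u_1^Q,u_2^Q)$. So $\Theta_W$ is $F$-regular, and \eqref{eq:theta} gives $3\mu\ge\kappa+tx$. Let $t\to1$ and $x\to\mu$.

\textbf{Step 4.} \emph{In case {\upshape(iii)}, we have $4\mu\ge\kappa+\vol(L)$.}

We use a variant of the basis type divisors of \cite{FO}. Let $F'$ be the fiber of $X'$ over a general closed point $b\in B'$, and let $\varpi$ be a uniformizer at $b$. Near $F'$, the morphism $\rho$ extends to a birational morphism to $\PP^2\times B'$, and $\pi^*L$ is the pull-back of $\OO(1)$. So a nonzero $\sigma\in H^0(X',m\pi^*L)$ can be written as $\varpi^j\varphi$. Here $j$ is the order of $\sigma$ along $F'$, and $\varphi\in\OO_{B',b}[x_0,x_1,x_2]$ is a form of degree $m$ which is nonzero modulo $\varpi$.

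Let $\beta$ be the lexicographically leading monomial of $\varphi$ modulo $\varpi$. By Gaussian elimination, exactly $h^0(m\pi^*L)$ pairs $(j,\beta)$ occur. For each $\beta$ that occurs, choose a section $\sigma_\beta=\varpi^{j_\beta}\varphi_\beta$ with leading monomial $\beta$ and with $j_\beta$ maximal. Then
\[
\sum_\beta j_\beta\ge h^0(m\pi^*L)-\binom{m+2}2 .
\]
Put $e=\binom{m+2}3$ and
\[
\Theta=\frac1{e+1}\sum_\beta\bigl(\operatorname{div}\sigma_\beta-j_\beta F'\bigr).
\]

The product of all monomials of degree $m$ is $(x_0x_1x_2)^e$. So the leading monomial of $\varphi=\prod\varphi_\beta$ modulo $\varpi$ divides $(x_0x_1x_2)^e$. It follows that
\[
\varphi^{\lceil Q/(e+1)\rceil}\notin(x_0^Q,x_1^Q,x_2^Q)\qquad\text{for }Q\gg0 .
\]
Thus the affine cone over $\Theta_W$ is $F$-regular at the origin. By openness and homogeneity it is $F$-regular everywhere, and hence so is $\Theta_W$.

Since $\pi^*F\equiv NF'$, we have $\Theta\equiv\pi^*(tL-\theta F)$ with
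\[
t\le\frac{m}{e+1}\binom{m+2}2<3,\qquad\theta=\frac{\sum j_\beta}{N(e+1)} .
\]
As $\vol(\pi^*L)=N\vol(L)$, we get $\limsup_m\theta\ge\vol(L)$. Now apply \eqref{eq:theta} with $s=3$.

\textbf{Step 5.} \emph{Conclusion.}

If $v\ge2$, then case (iii) does not occur and $\mu\ge\kappa/3$. Take $x=\kappa/3$ in \eqref{eq:mu}. For $v\ge3$ this gives $\vol(L)\ge\kappa$ at once. For $v=2$ it gives the same bound, because $(\frac13+\frac{z^2}2)/(1+2z)\ge\frac16$.

If $v=1$, take $x=\min\{\mu,\kappa/2\}$. Since $(1+2z^2)/(1+2z)\ge\frac57$, inequality \eqref{eq:mu} gives $\vol(L)\ge\frac{12}7x$. If $x=\kappa/2$, we are done. Otherwise we are in case (iii), by Steps~2 and~3. Then Step~4 gives
\[
\vol(L)\ge\frac{12}7\mu\ge\frac37\bigl(\kappa+\vol(L)\bigr),
\]
that is, $\vol(L)\ge\frac34\kappa$.
\end{proof}

\begin{rem}
Regularity of the generic fiber does not exclude case (iii). Let $p=2$, and let $\varphi(x_0,x_1)$ be a quintic form over $k$ with distinct roots. Over $k(t)$, consider the surface $z^2+t\varphi^2+y^5=0$ in $\PP(1,1,2,5)$. It is regular except at five points, each of which is resolved by two crepant blow-ups. The resolution is a regular minimal surface with $K^2=1$. Over $k(\sqrt t)$ the equation becomes $w^2=y^5$, and the normalization is $\PP^2$.
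\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:regular} we may assume that $q>0$. It suffices to prove (3) and (4), since they imply (2) and hence (1).

Suppose first that some connected finite \'etale cover of $X$ has an Albanese image of dimension at least $2$. Proposition~\ref{prop:alb2} for that cover gives $\vol(X)\ge2\chi(\omega_X)$. If $\alpha(X)$ is a curve, the base of the Albanese fibration has genus $q$. Then $\vol(X)\ge\frac32(q-1)$ by Proposition~\ref{prop:wild}. Adding these two bounds with weights $\frac23$ and $\frac13$ gives (4).

Suppose now that every such cover has a curve as its Albanese image. Let $f\colon X\to B$ be the Albanese fibration, so that $g=q$. Then $X_m=X\times_BB_m$ for an \'etale cover $B_m\to B$, and $X_m\to B_m$ is the Albanese fibration of $X_m$. So $q(X_m)-1=m^{2q}(g-1)$. Lemma~\ref{lem:compare} for $X_m$ and \eqref{eq:pgm} give
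\[
\chi(\omega_X)\le h+g-1 .
\]
If $h=0$, both (3) and (4) follow from Proposition~\ref{prop:wild}.

Let $h>0$. Let $\EE\subset f_*\omega_X$ be the sum of the images of all maps $P\to f_*\omega_X$, where $P$ runs over the line bundles on $B$ of finite order prime to $p$. For these $P$ we have $h^0(\EE\otimes P)=h^0(f_*\omega_X\otimes P)\ge h$. They are dense in $\Pic^0(B)$, so $h^0(\EE\otimes P)\ge h$ for all $P\in\Pic^0(B)$.

Choose maps $P_i\to\EE$ as above, for $1\le i\le r$, which give a basis at the generic point. The saturations of $P_1\oplus\dots\oplus P_i$ filter $\EE$, and the quotients are line bundles of degrees $\delta_i\ge0$. Twisting by a general $P$ gives $h\le\sum\max\{0,\delta_i-g+1\}$. At least one term is positive, so
\[
\delta:=\deg\EE=\sum\delta_i\ge h+g-1\ge\chi(\omega_X).
\]
Finitely many $P$ suffice to generate $\EE$. So for sufficiently divisible $m$ prime to $p$, the pull-back of $\EE$ to $B_m$ is globally generated. Apply Proposition~\ref{prop:sheaf} to $X_m$, divide by $m^{2q}$ and let $m\to\infty$. If $v\ge2$, we get $\vol(X)\ge2\delta$, which proves (3). In all cases we get
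\[
\vol(X)\ge\min\Bigl\{\frac32\delta,\ \frac43\delta+\frac23(g-1)\Bigr\}\ge\frac43\delta+\frac16(g-1),
\]
because $\delta\ge g$. This proves (4).
\end{proof}

\begin{exa}\label{exa}
The first construction below is known over $\mathbb C$ (cf.~\cite{Ko,CoP}). We check that it works for every $p$. Let $\mathcal N$ be a very ample line bundle of degree $n$ on a smooth curve $B$ of genus $g$. Consider the $\PP(1,1,2,5)$-bundle whose coordinates $x_0,x_1,y,z$ generate the sheaves $\mathcal N,\mathcal N,\OO_B,\OO_B$. Let $H$ be its tautological class, and let $f\colon X\to B$ be a general member of $|10H|$.

Away from $x_0=x_1=0$ this system is an immersion, so $X$ is smooth there. Along $x_0=x_1=0$ the equation reduces to $z^2+y^5=0$ with $yz\ne0$, which is smooth in every characteristic. By adjunction, $K_X=H+f^*(2\mathcal N+K_B)$, which is nef. Moreover $H^3\cdot X=2n$, $f_*\omega_X=(\mathcal N^3\otimes\omega_B)^{\oplus2}$, $R^1f_*\omega_X=0$ and $R^2f_*\omega_X=\omega_B$. Hence $q(X)=g$ and
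\[
K_X^3=8n+6(g-1),\qquad\chi(\omega_X)=6n+3(g-1).
\]
Thus $K_X^3=\frac43\chi(\omega_X)+2(g-1)$. This gives equality in Theorem~\ref{thm:main}(1) for $g=0$, and in (2) for $g=1$, with arbitrarily large $\chi(\omega_X)$.

For (3), take $g=1$ and a general member of $|8H|$ in the $\PP(1,1,1,4)$-bundle attached to $\mathcal N,\mathcal N,\mathcal N,\OO_B$. The same computation gives a smooth $3$-fold with $q=1$, $v=2$, $K_X^3=24n$ and $\chi(\omega_X)=12n$.
\end{exa}

\end{document}
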